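\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[authoryear,round]{natbib}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{ass}{Assumption}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title{Coin Flipping and Optimal Stopping:\\ Beating the Majority Protocol Against $n-1$ Corruptions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct an $n$-party, $r$-round coin-flipping protocol with bias $O(n^{3/4}\sqrt{\log r/r})$ against $n-1$ malicious parties, assuming one-way functions and constant-round secure computation with identifiable abort. For many parties, the best known bound had been the $\Theta(n/\sqrt r)$ of the 1985 majority protocol. Small constant bias now takes $O(n^{3/2}\log n)$ rounds instead of order $n^2$. We treat an abort as a stopping decision and design the information on which it is based. A multiplier converts the adversary's gain, which nobody else observes, into a public \emph{price} recorded against each party. The protocol then hides later coins behind larger masks for the parties whose price has grown. We also show that no other rule for sizing these masks can reduce the adversary's displacement of the vote by more than a factor $O(\sqrt{\log r})$.
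\end{abstract}

\noindent\textbf{Keywords:} coin flipping, dishonest majority, optimal stopping, information design, duality

\section{Introduction}\label{sec:intro}

Lotteries, audits and elections of leaders all need a random bit that no participant controls. When most participants may collude, the main threat is quitting: a party who sees an unwelcome outcome coming can stop sending messages, and the others must still agree on a bit. \citet{cleve1986} proved that this lets an efficient adversary bias any $r$-round protocol by $\Omega(1/r)$. The classical defense is the majority protocol of \citet{abcgm1985}. The parties flip many coins and output their majority, so that each quitter spoils only one coin. With $n$ parties the bias is $\Theta(n/\sqrt r)$. Much better protocols are known for very few parties, or when a constant fraction is honest. For many parties, of whom all but one may be corrupt, the majority protocol has remained the best known; see \citet[Section 1.5]{bhlt2017} and \citet{bhmo2018}. The latter paper shows that the factor $1/\sqrt r$ is necessary, up to logarithms, once $n\ge r^{\Omega(1)}$, and leaves a gap of a factor $n$. Must every corrupt party be worth a whole coin to the adversary?

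There is a natural reason to think so. A coin has to be hidden from every set of $n-1$ parties. Hence any one party can destroy it, and the survivors never learn its value. The known remedy is to give each possible set of survivors a noisy backup of the coin. But a large coalition holds the backups of all its own subsets, and can average the noise away.

\textbf{Outline of contribution.} We show that the answer is no. Our protocol lets the adversary see each coin and destroy it, but limits the total that can be gained this way.

\textit{Pricing the abort.} Our analysis resembles the method that \citet{ksz2024} developed for persuading an agent who chooses when to stop. They pass from strategies to the joint law of stopping outcomes, price the linear constraints on that law with a multiplier, and obtain the design from a one-dimensional differential equation. Here the stopping agent is the adversary. Each coin is announced with a private \emph{mask} of every party added to it. The adversary can remove all masks except an honest party's, and this imposes a linear constraint on the law of the destroyed coins. With the right multiplier on that constraint, the destroyed coins drop out of the Lagrangian and only the honest party's masks remain (Theorem~\ref{thm:price}). Those masks are published afterwards, so the protocol can respond to them.

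\textit{Application 1: All but one party corrupted.} The protocol does not know who is honest, so it keeps an account for everybody and enlarges a party's mask when that account grows. This gives our main result, bias $O(n^{3/4}\sqrt{\log r/r})$ against $n-1$ corruptions (Theorems~\ref{thm:dealer} and~\ref{thm:main}). It improves on the majority protocol whenever $n/\log^2 r$ is large, and by a polynomial factor when $n=r^{\Omega(1)}$. For $r^{1/2}\le n\le r^{2/3-\varepsilon}$ the bias tends to zero, whereas the majority protocol has constant bias.

\textit{Application 2: The limits of mask design.} For every rule that sizes the masks, some adversary displaces the vote by $\Omega(n^{3/4})$ standard deviations of one coin (Proposition~\ref{prop:limit}). Our rule meets this bound up to a factor $O(\sqrt{\log r})$. This is a statement about our class of protocols. We do not determine the best exponent of $n$ over all protocols.

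\subsection{Related literature}

\paragraph{Fair coin flipping.} \citet{mns2016} attain bias $O(1/r)$ for two parties, and \citet{ht2017} attain $O(\log^3r/r)$ for three. For constant $n$, \citet{boo2015} attain $O(1/r)$ when fewer than $2n/3$ parties are corrupt, and \citet{ao2016} come within a polylogarithmic factor when fewer than $3n/4$ are. The closest earlier work is \citet{bhlt2017}, which beats the majority protocol against $n-1$ corruptions for $n\le\frac12\log\log r$. When a constant fraction is honest, the factor $n$ can be removed \citep{boo2015,chor2022}. In the other direction, \citet{bhmo2018} bias any protocol with $n^k\ge r$ by about $1/(\sqrt r\log^kr)$. Protocols based on delay functions \citep{bcdg2026} rely on timing assumptions and lie outside the model studied here.

\paragraph{Information design and stopping.} Our relaxation and multiplier resemble those of \citet{ksz2024}, but we use none of their theorems. Their constraint is obedience and their multiplier is indexed by time. Our constraint expresses the adversary's ignorance, and our multiplier is indexed by a party's own account. Linear-programming duality was used earlier by \citet{bhlt2017} to bound the value of abort strategies in a given protocol. Hiding a coin behind noise is also central to their protocol and to that of \citet{ht2017}.

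\paragraph{Tracing.} Our accounts resemble the correlation scores of fingerprinting codes \citep{bs1998,tardos2008} and of statistical fraud detection in Byzantine agreement \citep{ks2016,hpz2023}. Those scores single out corrupt parties in order to exclude them. Ours rise for the \emph{honest} party, whose mask the adversary cannot remove, and a high score earns protection. On the attacker's side, \citet{bhmo2018} use differential privacy to make an abort nearly independent of which party is honest.

\section{The Framework}\label{sec:framework}

\subsection{Model}

\paragraph{Primitives.} There are $n\ge2$ parties, who communicate in synchronous rounds and have a broadcast channel. The numbers $n$ and $r$ are at most polynomial in a security parameter. A polynomial-time adversary corrupts any proper subset of the parties at the outset and controls them completely. It is \emph{rushing}: in each round it sees the honest messages before sending its own. A coin-flipping protocol has \emph{bias $\varepsilon$} if two conditions hold, up to negligible error. Without corruptions, the parties output a common uniform element of $\{-1,+1\}$. Against every adversary, the honest parties output a common element, which is $+1$ with probability within $\varepsilon$ of $1/2$.

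\begin{ass}\label{ass:mpc}
One-way functions exist. For some constant $\rho$, any set of parties can compute any polynomial-size randomized circuit in $\rho$ rounds with \emph{identifiable abort}, even if all but one of them are corrupt. That is, they securely emulate a trusted party who shows the adversary the corrupt parties' outputs, after which the adversary either releases all outputs or names a corrupt party. In the second case the honest parties learn only that name.
\end{ass}

This is the usual tool in the area \citep{boo2015,bhlt2017}. \citet{crsw2022} obtain it with $\rho=4$, without trusted setup, from standard polynomial-time assumptions.

\paragraph{The dealer model.} We design the protocol in an idealized model and remove the idealization in Theorem~\ref{thm:main}. Initially all parties are \emph{live}. A dealer samples private values for the live parties and shows the adversary those of the corrupt ones. The adversary either accepts the deal or names a live corrupt party. After an accepted deal, a party asked to reveal a dealt value may broadcast it or stay silent, but cannot alter it. Parties that are named or silent are removed for good. In this model the adversary is rushing and computationally unbounded.

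\paragraph{Masked votes.} A \emph{sign} is a uniform element of $\{-1,+1\}$, and all signs drawn by the dealer are independent. A \emph{masked vote} is specified by odd integers $N$ and $R$ and a \emph{mask rule}, which assigns to each live party $i$ an integer $k_i\ge0$ as a function of the public transcript. A running total $X$ starts at $0$. Each step $t=1,\dots,R$ has three stages.
\begin{enumerate}
\item \textbf{Deal.} The dealer draws a \emph{coin} $c_t$, the sum of $N$ signs. For each live $i$ it draws a \emph{mask} $\xi_{i,t}$, the sum of $k_i$ signs. It splits
\[
y_t=c_t+\sum_{i\text{ live}}\xi_{i,t}
\]
into uniformly random additive shares, one per live party, modulo a power of two exceeding $2(N+\sum_ik_i)$. Party $i$ receives its share and its mask. If the adversary names a party, the deal is attempted afresh without it. The symbols $c_t,\xi_{i,t},y_t$ refer to the accepted attempt.
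\item \textbf{Announce.} The live parties reveal their shares. If any is silent, the step is \emph{cancelled}. Otherwise $y_t$ is now public.
\item \textbf{Unmask.} The parties still live reveal their masks, whether or not the step was cancelled. If it was not, $y_t$ minus the sum of the revealed masks is added to $X$.
\end{enumerate}
The output is $\sign(X)$, with $\sign(0)=+1$. Taking $N=1$ and $k_i=0$ gives a version of the majority protocol.

\subsection{The relaxed problem}

Let $S=\sum_{t=1}^Rc_t$, including the cancelled coins. Let $\cC$ be the set of cancelled steps. Let $\cW$ be the set of pairs $(j,t)$ such that $t\notin\cC$ and $j$ withholds its mask in step $t$. Then
\begin{equation}\label{eq:split}
X-S=-\sum_{t\in\cC}c_t+\sum_{(j,t)\in\cW}\xi_{j,t}.
\end{equation}
Each cancellation removes a party, so $|\cC|\le n-1$, and each party occurs in $\cW$ at most once. It suffices to bound the \emph{displacement} $X-S$.

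\begin{lem}\label{lem:couple}
Against any adversary, $\sign(S)$ is uniform, and for every $D\ge0$,
\[
\P\big(\sign(X)\ne\sign(S)\big)\le\P(|X-S|>D)+\frac{D+1}{\sqrt{NR}}.
\]
\end{lem}
\begin{proof}
See Appendix~\ref{app:framework}.
\end{proof}

The difficult term in \eqref{eq:split} is the first, because the honest parties never see a cancelled coin. Fix one step and an honest party $h$ with $k=k_h\ge1$, and let $d\in\{0,1\}$ indicate cancellation. Any strategy of the adversary induces a joint law $f$ of $(c,\xi_h,d)$. When it decides, the adversary knows $c$ and $\xi_h$ at most through their sum. Given that sum, the $N+k$ underlying signs are exchangeable. Hence $f$ is feasible in the relaxed problem
\begin{equation}\label{eq:relaxed}
\sup_f\ \E_f[-dc]\qquad\text{subject to}\qquad\E_f\big[d\,(kc-N\xi_h)\big]=0,\tag{R}
\end{equation}
where $f$ ranges over laws with the prescribed marginal on $(c,\xi_h)$.

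\subsection{The multiplier}

Attach a multiplier $\lambda$ to the constraint in \eqref{eq:relaxed}. The Lagrangian is
\[
\E_f\big[(\lambda k-1)\,dc-\lambda N\,d\xi_h\big].
\]
At $\lambda=1/k$ the coin disappears, and what remains depends only on $h$'s mask. Accordingly, write $k_{h,t}$ for the size of $h$'s mask in step $t$, and define the \emph{price}
\[
\Lambda_h=\sum_{t\in\cC}\frac{\xi_{h,t}}{k_{h,t}}.
\]
Up to the factor $N$, the price tracks the cancelled coins with high probability.

\begin{thm}[Pricing the abort]\label{thm:price}
Consider a masked vote whose rule always sets $k_i\ge1$. Fix any adversary, any honest party $h$, and $z>0$. With probability at least $1-2e^{-z^2/2}$,
\begin{equation}\label{eq:price}
|X-S|\le N|\Lambda_h|+2zN\sqrt n+\sum_{(j,t)\in\cW}|\xi_{j,t}|.
\end{equation}
\end{thm}
\begin{proof}
See Appendix~\ref{app:framework}.
\end{proof}

\subsection{Recipe for choosing the masks}\label{sec:recipe}

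The first term in \eqref{eq:price} calls for a large mask for $h$, and the last calls for small masks for everybody else. The following calculation suggests how to reconcile them without knowing $h$. It is a guide only, and the proofs do not rely on it.
\begin{enumerate}
\item \textbf{Find a budget.} Let $w_i$ be the sum of $\xi_{i,t}/\sqrt{k_{i,t}}$ over cancelled steps. By timing its aborts, the adversary can move the vector $w$ by about $z\approx\sqrt{\log R}$ in any one direction per cancellation. Thus $\sum_iw_i^2$ stays below about $z^2n^2$.
\item \textbf{Write the equation for the price.} If the standard deviation of a mask is $a(w_i)=\sqrt{k_i}$, then the price evolves according to $\Lambda'(w)=1/a(w)$.
\item \textbf{Spend the budget.} The choice $a(w)=1+w^2/(z^2n)$ keeps $\sum_ia(w_i)=O(n)$. It gives $\Lambda(w)=z\sqrt n\arctan\big(w/(z\sqrt n)\big)$, which is \emph{bounded}.
\end{enumerate}
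With $N\approx\sqrt n$, all three terms of \eqref{eq:price} are then $O(zn)$. The standard deviation of $S$ is about $n^{1/4}\sqrt R$, so the bias should be $O(zn^{3/4}/\sqrt R)$.

\section{Application 1: All but One Party Corrupted}\label{sec:main}

\subsection{Setup}

We use an integer version of the recipe. Let $R\ge n$ be odd, let $N$ be the least odd integer with $N\ge\sqrt n$, and put
\[
Z=\lceil6\ln R\rceil,\qquad z=\sqrt Z.
\]

\paragraph{The escalation rule.} Each party $i$ has a \emph{level} $\ell_i$ and a \emph{balance} $u_i$, both initially $0$. Its mask size is $k_i=4^{\ell_i}$. After a cancelled step, every revealed mask is added to its owner's balance. If now
\[
u_i^2\ge Zn\,8^{\ell_i}\qquad\text{and}\qquad2^{\ell_i}<8n,
\]
then $i$ is \emph{promoted}: $\ell_i$ increases by one and $u_i$ is reset to $0$. Levels and balances change at no other time. The second condition ensures $k_i\le256n^2$, so the dealer is efficient.

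\subsection{The guarantee}

\begin{thm}[Dealer model]\label{thm:dealer}
Under the escalation rule, against any adversary that corrupts at most $n-1$ parties, $|X-S|\le29zn$ with probability at least $1-6/R$. Consequently the output differs from the uniform bit $\sign(S)$ with probability at most $36\,z\,n^{3/4}/\sqrt R$.
\end{thm}
\begin{proof}
See Appendix~\ref{app:dealer}.
\end{proof}

The dealer takes no private inputs and keeps no state between deals. It is therefore easy to replace by secure computation.

\begin{thm}[Main result]\label{thm:main}
Under Assumption~\ref{ass:mpc}, for all $n,r\ge2$ there is a polynomial-time $n$-party, $r$-round coin-flipping protocol with bias
\[
O\!\left(n^{3/4}\sqrt{\frac{\log r}{r}}\right)
\]
against any $n-1$ corruptions. The implied constant depends only on $\rho$.
\end{thm}
\begin{proof}
See Appendix~\ref{app:compile}.
\end{proof}

\subsection{Discussion}

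\paragraph{The masks must adapt.} Suppose all masks have the same fixed size $k$. If $k\le N$, an adversary with one honest party $h$ gains order $\sqrt N$ per abort by cancelling when $c_t+\xi_{h,t}<0$. If $k>N$, it gains at least that order by withholding positive masks. Either way it gains a constant fraction of a coin per party, as in the majority protocol. Under escalation, the first attack drives up $h$'s balance and soon enlarges the one mask that the adversary cannot remove.

\paragraph{No party is ever identified as honest.} The adversary is free to get corrupt parties promoted, and then to withhold their large masks. The proof shows that the standard deviations of all $n$ masks nevertheless sum to at most $8n$. Promotions cost aborts, and there are too few aborts to promote many parties far.

\section{Application 2: The Limits of Mask Design}\label{sec:limit}

Measured in units of $\sqrt N$, the standard deviation of one coin, the displacement in Theorem~\ref{thm:dealer} is $O(n^{3/4}\sqrt{\log R})$. A different coin size or a cleverer rule cannot lower the exponent.

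\begin{prop}\label{prop:limit}
For every masked vote with $R\ge n$, some adversary that corrupts $n-1$ parties achieves $\E[X-S]\ge n^{3/4}\sqrt N/30$.
\end{prop}
\begin{proof}
See Appendix~\ref{app:limit}.
\end{proof}

The attack reveals nothing about who is honest, so no account can detect it. If some mask has standard deviation at least $n^{-1/4}\sqrt N$, its owner withholds it selectively. Otherwise the masks together are small enough that $y_t$ itself is informative about $c_t$, and any party can cancel on the basis of $y_t$. The two attacks balance at the exponent $3/4$.

\section{Extensions}\label{sec:ext}

\subsection{More honest parties}

The protocol combines with the familiar device of electing a committee \citep[see][]{chor2022}. Only committee members hold shares and masks. An outsider can interrupt a deal, but this costs only time.

\begin{cor}\label{cor:committee}
Under Assumption~\ref{ass:mpc} there is a constant $C$ with the following property. If at least $g$ of the $n$ parties are honest and $r\ge Cn$, there is an $r$-round protocol with bias $O\big((n/g)^{3/4}(\log r)^{5/4}/\sqrt r\big)$.
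\end{cor}
\begin{proof}
See Appendix~\ref{app:ext}.
\end{proof}

\subsection{Simulation-based fairness}

Theorem~\ref{thm:dealer} says that the output almost always equals a bit that the adversary cannot influence. This yields the stronger, simulation-based form of fairness.

\begin{cor}\label{cor:sim}
In the dealer model, every adversary has a simulator that receives only a uniform bit $b$ and has the following property. The pair (simulated view, $b$) is within statistical distance $36zn^{3/4}/\sqrt R$ of the pair (real view, honest output).
\end{cor}
\begin{proof}
See Appendix~\ref{app:ext}.
\end{proof}

\section{Conclusion}

The majority protocol is not optimal for many parties, even when only one is honest. By controlling what the adversary knows when it aborts, a protocol can make the adversary's gain measurable from public data and then cap it. Two questions remain open. One is the best exponent of $n$ over all protocols, which we have shown to be at most $3/4$. The other is whether the factor $n$ can be improved from one-way functions alone, which suffice for the majority protocol.

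\appendix

\section{Proofs for the Framework}\label{app:framework}

Fix an honest party $h$, and let the adversary draw all its randomness at the outset. We use one standard inequality \citep[Theorem 4 and the proof of Theorem 2]{hoeffding1963}. If $V$ is the sum of $m$ draws, with or without replacement, from a finite population of values in $\{-1,+1\}$, then
\begin{equation}\label{eq:hoeffding}
\E\,e^{\theta(V-\E V)}\le e^{\theta^2m/2}\qquad\text{for all real }\theta.
\end{equation}

Let $\cG_t^-$ be the $\sigma$-field generated by the adversary's randomness, everything the dealer drew before the accepted attempt of step $t$, and the shares and masks that this attempt gives to parties other than $h$. Let $\cG_t$ be generated by $\cG_t^-$ and $h$'s share in that attempt.

\begin{lem}\label{lem:view}
Consider the $N+k_{h,t}$ signs that form $c_t$ and $\xi_{h,t}$. Given $\cG_t^-$, they are independent and uniform. Given $\cG_t$, they are uniform over all sign vectors with sum $c_t+\xi_{h,t}$. The event $\{t\in\cC\}$ belongs to $\cG_t$.
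\end{lem}

\begin{proof}
In any attempt, the dealer may draw the shares of the parties other than $h$ uniformly and independently, and then solve for $h$'s share. So, given the earlier draws, the values handed to the other parties are independent of the signs in question. Whether the attempt takes place and is accepted depends only on the adversary's randomness, the earlier draws and these values. This proves the first claim.

Given $\cG_t^-$, the share of $h$ is a one-to-one function of $c_t+\xi_{h,t}$, because the modulus exceeds the range of $y_t$. This proves the second claim.

When the adversary decides whether to cancel, it has seen at most the earlier history, the shares of step $t$, and the corrupt parties' masks. All of these are $\cG_t$-measurable.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:couple}]
By Lemma~\ref{lem:view}, each $c_t$ is a sum of $N$ signs that are independent of the earlier coins. So $S$ is a sum of $NR$ independent signs. Since $NR$ is odd, $S$ is odd and $\sign(S)$ is uniform. Every value of $S$ has probability at most $1/\sqrt{NR}$, and $[-D,D]$ contains at most $D+1$ odd integers. If $|X-S|\le D<|S|$, then $X$ and $S$ have the same sign.
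\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:price}]
Let $e_t=c_t-N\xi_{h,t}/k_{h,t}$. Fix $t$, and abbreviate $k=k_{h,t}$ and $Y=c_t+\xi_{h,t}$. Then
\[
e_t=-\frac{N+k}{k}\Big(\xi_{h,t}-\frac{kY}{N+k}\Big)=\frac{N+k}{k}\Big(c_t-\frac{NY}{N+k}\Big).
\]
By Lemma~\ref{lem:view}, given $\cG_t$, the variables $\xi_{h,t}$ and $c_t$ are sums of $k$ and of $N$ draws without replacement from a population of $N+k$ signs with total $Y$. Both brackets therefore have conditional mean zero.

If $k\le N$, apply \eqref{eq:hoeffding} to the first expression and use $(N+k)^2/k\le4N^2$. If $k>N$, apply it to the second and use $N(N+k)^2/k^2\le4N\le4N^2$. In both cases
\[
\E\big[e^{\theta e_t}\mid\cG_t\big]\le e^{2\theta^2N^2}.
\]

Let $d_t=\mathbf 1\{t\in\cC\}$. It is $\cG_t$-measurable, as are $d_s$ and $e_s$ for all $s<t$. Conditioning successively on $\cG_R,\dots,\cG_1$ gives
\[
\E\exp\Big(\theta\sum_td_te_t-2\theta^2N^2\sum_td_t\Big)\le1.
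\]
Since $\sum_td_t\le n$, it follows that $\E\exp(\theta\sum_{t\in\cC}e_t)\le e^{2\theta^2N^2n}$. Markov's inequality with $\theta=\pm z/(2N\sqrt n)$ yields
\[
\P\Big(\Big|\sum_{t\in\cC}e_t\Big|>2zN\sqrt n\Big)\le2e^{-z^2/2}.
\]
Finally, $\sum_{t\in\cC}c_t=N\Lambda_h+\sum_{t\in\cC}e_t$. Substituting this in \eqref{eq:split} gives \eqref{eq:price}.
\end{proof}

\section{Proofs for the Main Application}

\subsection{Proof of Theorem~\ref{thm:dealer}}\label{app:dealer}

For the analysis, we update the account of \emph{every} party that was dealt a mask in a cancelled step, including a party that does not reveal it. Such a party is removed in that step, so this convention does not affect the execution. The account of a removed party is frozen from then on.

At the start of an attempt, let $w_i=u_i/2^{\ell_i}$ for all $i\le n$. Let $\varepsilon_i$ be the mask dealt to $i$ in that attempt divided by $2^{\ell_i}$, with $\varepsilon_i=0$ if $i$ has been removed.

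\medskip\noindent\underline{Step 1: a likely event.} Call an attempt \emph{regular} if
\[
|\varepsilon_i|\le z\ \text{ for all }i,\qquad\text{and}\qquad\langle w,\varepsilon\rangle\le z\|w\|_2.
\]
Given the history before the attempt, $w$ is fixed and the $\varepsilon_i$ are independent. By \eqref{eq:hoeffding} they satisfy $\E e^{\theta\varepsilon_i}\le e^{\theta^2/2}$. So an attempt is irregular with conditional probability at most $(2n+1)e^{-z^2/2}$.

Each failed attempt removes a party, so there are at most $R+n-1\le2R$ attempts in total. Also $e^{-z^2/2}\le R^{-3}$ and $n\le R$. Hence, except with probability at most
\[
\frac{2R(2R+1)+2}{R^3}\le\frac6R,
\]
all attempts are regular and \eqref{eq:price} holds. We work on this event. The remaining steps are deterministic.

\medskip\noindent\underline{Step 2: few promotions.} Define
\[
\Psi=\sum_{i=1}^n\Big(w_i^2+Zn\,(2^{\ell_i}-1)\Big).
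\]
Initially $\Psi=0$, and $\Psi$ changes only after cancelled steps. Adding the masks to the balances changes it by
\[
2\langle w,\varepsilon\rangle+\|\varepsilon\|_2^2\le2z\sqrt\Psi+Zn.
\]
A promotion of $i$ requires $w_i^2\ge Zn\,2^{\ell_i}$. It resets $w_i$ to zero and adds $Zn\,2^{\ell_i}$ to the second summand, so it does not increase $\Psi$.

We claim that $\Psi\le7Znm$ after $m$ cancellations. If this holds for some $m\le n$, then $\sqrt\Psi\le3zn$, and the next cancellation adds at most $6Zn+Zn$. The claim follows by induction. Since there are fewer than $n$ cancellations, at all times
\begin{equation}\label{eq:levels}
\sum_{i=1}^n2^{\ell_i}\le n+\frac{\Psi}{Zn}\le8n.
\end{equation}
As $n\ge2$, every party has $2^{\ell_i}<8n$. So the second condition for promotion always holds.

\medskip\noindent\underline{Step 3: withheld masks.} Each party $j$ occurs in $\cW$ at most once. Its level in that step is its final level, and its mask has absolute value at most $z2^{\ell_j}$. By \eqref{eq:levels},
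\[
\sum_{(j,t)\in\cW}|\xi_{j,t}|\le8zn.
\]

\medskip\noindent\underline{Step 4: the price is bounded.} Consider the cancelled steps in which $h$ has level $\ell$. The sum of its masks over these steps is its balance just after the last of them, before any reset. Before that last addition, the balance had absolute value below $z\sqrt n\,8^{\ell/2}$, since otherwise $h$ would already have been promoted. The last addition has absolute value at most $z2^\ell$. In all of these steps $k_{h,t}=4^\ell$. Summing over levels,
\[
|\Lambda_h|\le\sum_{\ell\ge0}\frac{z\sqrt n\,8^{\ell/2}+z2^\ell}{4^\ell}=(2+\sqrt2)\,z\sqrt n+2z\le5z\sqrt n.
\]

\medskip\noindent\underline{Step 5: conclusion.} We have $\sqrt n\le N\le3\sqrt n$. Inserting Steps 3 and 4 in \eqref{eq:price},
\[
|X-S|\le7zN\sqrt n+8zn\le29zn.
\]
By Lemma~\ref{lem:couple}, the output differs from $\sign(S)$ with probability at most
\[
\frac6R+\frac{29zn+1}{n^{1/4}\sqrt R}\le\frac{36\,z\,n^{3/4}}{\sqrt R}.
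\]
This proves the theorem. \qed

\subsection{Proof of Theorem~\ref{thm:main}}\label{app:compile}

Let $R$ be the largest odd integer not exceeding $r/(2\rho+2)$. If $R<n$, then $r=O(n)$, and the claimed bound exceeds $1/2$ for a suitable constant. In that case it suffices to let one party announce a random bit, with a default if it is silent. So assume $R\ge n$.

\medskip\noindent\underline{The protocol.} One-way functions yield a signature scheme that is existentially unforgeable under chosen-message attack \citep{rompel1990}. Replace each attempt by a call, among the live parties, to the protocol of Assumption~\ref{ass:mpc} for the following circuit. The live set and the mask sizes are public and are built into the circuit.

The circuit performs the deal and generates a fresh key pair. It gives every live party the verification key. It gives party $i$ its share and its mask, together with signatures on the messages $(i,\texttt{share},\text{value})$ and $(i,\texttt{mask},\text{value})$. The signing key is not output. Since $k_i\le256n^2$, the circuit has polynomial size.

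To reveal a value, a party broadcasts it with its signature. Any other behavior counts as silence. All honest parties hold the same verification key and see the same broadcasts. They therefore agree on the live set, the accounts and $X$. The number of rounds is at most $\rho(R+n-1)+2R\le(2\rho+2)R\le r$. Without corruptions $X=S$, so the output is uniform.

\medskip\noindent\underline{Security.} The calls are sequential and polynomially many, and each involves all honest parties. By the sequential composition theorem \citep{canetti2000}, we may replace them by ideal calls with identifiable abort, at the cost of a negligible error.

Given an efficient adversary $A$ against these ideal calls, define a dealer-model adversary $A'$ as follows. In each attempt, $A'$ generates a key pair itself. It signs the corrupt parties' values, passes them to $A$, and copies $A$'s decision to accept or to name a party. When an honest party reveals a value, $A'$ signs it and passes it to $A$. A corrupt party of $A'$ reveals its value exactly when $A$ broadcasts that value with a valid signature.

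The two executions coincide unless $A$ produces a valid signature on a message that was never signed under the current key. There are polynomially many keys, so this has negligible probability. By Theorem~\ref{thm:dealer}, the bias is at most $36zn^{3/4}/\sqrt R$. Since $R=\Theta(r)$ and $z=O(\sqrt{\log r})$, this is the claimed bound. \qed

\section{Proof of Proposition~\ref{prop:limit}}\label{app:limit}

If $V$ is a sum of $k\ge1$ signs, then $\E V^4\le3k^2$. H\"older's inequality gives
\[
\E|V|\ge\frac{(\E V^2)^{3/2}}{(\E V^4)^{1/2}}\ge\sqrt{k/3}.
\]

We first define a reference execution in which any party may misbehave. No deal is rejected. In each step $t\le\lfloor n/2\rfloor$, one live party $j_t$ is designated, as a function of the public transcript. All other behavior is honest.
\begin{itemize}
\item If some live party has $k_j\ge N/\sqrt n$, designate the first such party. It withholds its mask exactly when the mask is positive. The conditional expected increase in $X-S$ is
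\[
\tfrac12\E|\xi_{j_t,t}|\ge\frac{\sqrt N}{2\sqrt3\,n^{1/4}}.
\]
\item Otherwise $K=\sum_ik_i\le N\sqrt n$. Designate the first live party. It waits for the other shares, computes $y_t$, and withholds its own share exactly when $y_t<0$. By exchangeability, $\E[c_t\mid y_t]=Ny_t/(N+K)$. The conditional expected increase in $X-S$ is therefore
\[
\frac{N}{N+K}\cdot\frac{\E|y_t|}{2}\ge\frac{N}{2\sqrt{3(N+K)}}\ge\frac{\sqrt N}{2\sqrt6\,n^{1/4}}.
\]
\end{itemize}
In both cases the increase is at least $\gamma=\sqrt N/(2\sqrt6\,n^{1/4})$.

For each $h$, let $A_h$ corrupt everybody but $h$. It follows the reference execution until $h$ is first designated, and behaves honestly from then on. The event $h\notin\{j_1,\dots,j_t\}$ is determined before the deal of step $t$. Hence $A_h$ achieves
\[
\E[X-S]\ge\gamma\sum_{t\le\lfloor n/2\rfloor}\P\big(h\notin\{j_1,\dots,j_t\}\big),
\]
where the probabilities refer to the reference execution. Averaged over $h$, each probability is at least $1/2$. Since $\lfloor n/2\rfloor\ge n/3$, some $A_h$ achieves at least $\gamma n/6\ge n^{3/4}\sqrt N/30$. \qed

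\section{Proofs for the Extensions}\label{app:ext}

\begin{proof}[Proof of Corollary~\ref{cor:committee}]
Choose $R$ as in Appendix~\ref{app:compile}, and choose $C$ so that $R\ge n$. Put $m=\min\{n,\lceil2(n/g)\ln R\rceil\}$, so that $m\ge2$.

In a preliminary deal, the dealer draws a uniformly random set of $m$ of the $n$ parties and gives it to everyone. This is repeated until it is accepted. A given draw contains no honest party with probability zero if $m=n$, and with probability at most $(1-g/n)^m\le R^{-2}$ otherwise. There are at most $n\le R$ draws. So the accepted committee contains an honest party except with probability $1/R$.

Now run the masked vote with $m$ in place of $n$ in the definitions of $N$ and of the escalation rule. Only live committee members receive shares and masks. If none is left, the remaining steps add nothing to $X$. All live parties take part in the deals and follow the broadcasts. In the compiled protocol, outsiders receive only the verification keys.

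The proofs of Theorems~\ref{thm:price} and~\ref{thm:dealer} use $n$ in three ways. It bounds the number of mask holders and the number of cancellations, both of which are now at most $m$. It also bounds the number of failed attempts, which is still below $R$. The proofs therefore give bias at most $1/R+36zm^{3/4}/\sqrt R$. The number of rounds is at most $\rho(R+n)+2R\le r$, and the argument of Appendix~\ref{app:compile} removes the dealer.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sim}]
A failed attempt reveals nothing about its coin. So the dealer may draw $c_1,\dots,c_R$ in advance and reuse $c_t$ in all attempts of step $t$. This does not change the joint law of the adversary's view, the output and $S$.

Given $b$, the simulator draws these coins and negates all of them if $\sign(S)\ne b$. It then plays the dealer and the honest parties against the adversary. By symmetry, (simulated view, $b$) has exactly the law of (real view, $\sign(S)$). Theorem~\ref{thm:dealer} bounds the probability that the honest output differs from $\sign(S)$.
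\end{proof}

\end{document}
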